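\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathbf W}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Sym}{\mathrm{Sym}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{prop*}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qu}[thm]{Question}
\newenvironment{dem}{\noindent{\bf Proof.}}{\hfill$\square$\medskip}

\begin{document}

\title{The Smoothness Theorem is false for odd primes.}
\author{Claude}
\date{Autonomous unpublished manuscript}

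\begin{abstract}
Let $p$ be an odd prime. We construct a pro-$p$-group $G$ whose open subgroups
all have torsion-free abelianization, and for which
$H^n(G,\Z/p^2)\to H^n(G,\F_p)$ is not onto for any $n\geq 2$. This disproves
both assertions of the Smoothness Theorem of De Clercq and Florence. The
construction uses only the transfer and induced representations of finite
$p$-groups. The case $p=2$ is left open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Fix a prime $p$. The main result of \cite{DCF3}, called there the Smoothness
Theorem, is the following statement.

\medskip
(S): For all $n\geq1$, every $(1,1)$-cyclotomic pair is $(n,1)$-cyclotomic, and
every $(1,1)$-smooth profinite group is $(n,1)$-smooth.
\medskip

For a profinite group $G$ and untwisted coefficients, the first half says this:
if $H^n(K,\Z/p^2)\to H^n(K,\F_p)$ is onto for all open subgroups $K\subset G$
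when $n=1$, then the same holds for every $n$. Applied to absolute Galois
groups, (S) would derive the Norm Residue Isomorphism Theorem \cite{HW} from
Kummer theory.

This note began as a search for a simpler proof of (S). We do not give one,
because (S) is false: \emph{both halves fail for every odd $p$ and every
$n\geq2$} (Corollary \ref{coro}). We do not decide the case $p=2$. The Norm
Residue Isomorphism Theorem itself is not affected.

The counterexample rests on a central element $m$ that is congruent to a $p$-th
power $z^p$ modulo commutators. If the lifts of $m$ and $z$ to a central
extension by $\F_p$ do not commute, then this extension cannot lift mod $p^2$.
The task is to produce this configuration in a group that satisfies Kummer
theory. We start from a finite group and extract $p$-th roots of characters of
subgroups, one at a time. A condition on transfers, which survives each step by
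Clifford theory, keeps the configuration in place.

The closest earlier work is on centres. Engler and Koenigsmann \cite{EK} showed
that a maximal pro-$p$ Galois group splits over its maximal abelian normal
subgroup. Quadrelli and Weigel \cite[Theorem 1.2]{QW} proved an analogous
splitting for cyclotomically oriented Bloch--Kato pro-$p$-groups of finite
cohomological dimension. Our example shows that Kummer theory alone does not
split off the centre (Remark \ref{remcentre}). Forcing Kummer theory by an
infinite tower of extensions is an idea of De Clercq and Florence (their
cyclotomic closure); what is added here is the invariant of the tower. An
earlier approach to (S), through lifting Galois representations, was refuted by
Merkurjev and Scavia; see \cite[\S1.1]{DCF1}. Their work did not refute (S)
itself.

Subgroups of profinite groups, including commutator subgroups, are taken closed,
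and homomorphisms are continuous. A character is a homomorphism to $\C^\times$,
and $\widehat G$ is the group of characters of $G$.

\section{The counterexample.}

We recall the two notions that occur in (S), following \cite{DCF1}. All actions
of a profinite group factor through a finite quotient.

\begin{defi}
Let $G$ be a profinite group, and let $n\geq1$.
\begin{enumerate}
\item Let $T$ be a $G$-module, free of rank one over $\Z/p^2$. The pair $(G,T)$
is $(n,1)$-cyclotomic if
$H^n(K,T^{\otimes n})\to H^n(K,(T/p)^{\otimes n})$ is onto for every open
subgroup $K\subset G$.
\item The group $G$ is $(n,1)$-smooth if the following holds. Let $R$ be a
perfect $\F_p$-algebra with a $G$-action, $L$ a $G$-linearized invertible
$R$-module, and $c\in H^n(G,L)$. Then $c$ lifts to $H^n(G,L_2)$, for some
$G$-linearized invertible $\W_2(R)$-module $L_2$ lifting $L$.
\end{enumerate}
\end{defi}

Following W\"urfel \cite{W}, a pro-$p$-group is \emph{absolutely torsion-free}
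if $K^\ab$ is torsion-free for every open subgroup $K$. By Pontryagin duality,
this means that every $\widehat K$ is $p$-divisible.

\begin{thm}\label{main}
Let $p$ be odd. There exist an absolutely torsion-free pro-$p$-group $G$ and
classes $c_n\in H^n(G,\F_p)$, one for each $n\geq2$, with the following
property. If $T$ is any $G$-module, free of rank one over $\Z/p^2$, such that
$T/p$ is the trivial module $\F_p$, then $c_n$ does not lift to $H^n(G,T)$.
\end{thm}

\begin{rem}
No such group is $p$-adic analytic \cite{Q1}, or solvable \cite{Q2}, or a
right-angled Artin pro-$p$-group \cite{SZ}. In those three classes, absolutely
torsion-free groups have mod $p$ cohomology generated in degree one.
\end{rem}

\begin{coro}\label{coro}
Let $G$ be as in Theorem \ref{main}, and let $n\geq2$.
\begin{enumerate}
\item The pair $(G,\Z/p^2)$ is $(1,1)$-cyclotomic, but not $(n,1)$-cyclotomic.
\item The group $G$ is $(1,1)$-smooth, but not $(n,1)$-smooth.
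\item The group $H^n(G,\F_p)$ is not generated by the classes
$\Cor_K^G(x_1\cup\dots\cup x_n)$, with $K\subset G$ open and
$x_i\in H^1(K,\F_p)$.
\end{enumerate}
\end{coro}

\begin{dem}
For $K$ open, $\widehat K$ is $p$-divisible, so every homomorphism $K\to\F_p$
lifts to $\Z/p^2$. Thus $(G,\Z/p^2)$ is $(1,1)$-cyclotomic, and $G$ is
$(1,1)$-smooth by the Appendix. The class $c_n$ gives the negative statements in
(1) and (2), taking $R=L=\F_p$ in (2). The classes in (3) lift mod $p^2$, because
the $x_i$ do, and reduction commutes with cup-products and corestriction. So
$c_n$ is not a sum of such classes.
\end{dem}

Item (3) disproves the Smoothness Conjecture \cite[Conjecture 14.25]{DCFOr}, in
the form stated in \cite[\S2.3]{Q2}. It also disproves item (2) of the Symbols
Conjecture \cite[\S5.1]{DCF3}.

We prove Theorem \ref{main} in two stages. Section \ref{sectwo} treats $n=2$ and
$T=\Z/p^2$, and contains the whole construction. Section \ref{secgen} obtains
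all $n$ and all $T$ by taking a product with copies of $\Z_p$. In both sections,
$p$ is odd.

\section{Proof in degree two, with untwisted coefficients.}\label{sectwo}

\subsection{Transfers and commutators.}
We begin with standard facts. Let $K$ be a subgroup of a finite $p$-group $H$.
The corestriction $\Cor_K^H:\widehat K\to\widehat H$ is the dual of the transfer
$H^\ab\to K^\ab$. It has the following properties.
\begin{enumerate}
\item[(C1)] It is transitive, and it commutes with pull-back along a surjection
$H'\to H$.
\item[(C2)] For $\lambda\in\widehat H$, one has
$\Cor_K^H(\lambda|_K)=\lambda^{[H:K]}$.
\item[(C3)] For $\lambda\in\widehat K$, one has
$\Cor_K^H(\lambda)=\det\Ind_K^H(\lambda)$.
\end{enumerate}
Formula (C3) is in \cite{Ga}. By the definition of the transfer,
$\Cor_K^H(\lambda)(h)$ is the product of the non-zero entries of the monomial
matrix $\Ind_K^H(\lambda)(h)$. This product is the determinant, because the
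underlying permutation has odd order and is therefore even.

\begin{lem}\label{lemcomm}
Let $H$ and $A$ be profinite groups, with $A$ abelian. Let $K\subset H\times A$
be a subgroup, with image $\overline K$ in $H$. Then
$[K,K]=[\overline K,\overline K]\times\{1\}$. Hence $K^\ab$ embeds in
$\overline K^\ab\times A$.
\end{lem}

\begin{dem}
The commutator of $(h,a)$ and $(h',a')$ is $([h,h'],1)$.
\end{dem}

Here is the property that we carry through the construction.

\begin{defi}
An element $z$ of a finite $p$-group $H$ is transfer-trivial if
\begin{enumerate}
\item[(T1)] $\lambda(z)^p=1$ for all $\lambda\in\widehat H$, that is,
$z^p\in[H,H]$;
\item[(T2)] $\Cor_K^H(\lambda)(z)=1$ for all proper subgroups $K\subset H$ and
all $\lambda\in\widehat K$.
\end{enumerate}
\end{defi}

By (C1), it suffices to check (T2) when $[H:K]=p$. In that case, by (C2), it
follows from (T1) whenever $\lambda$ extends to $H$.

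\subsection{The finite groups $Q$ and $H_0$.}

Set $k:=\F_{p^2}$, and fix an $\F_p$-linear form $\ell:k\to\F_p$ with
$\ell(1)=1$. Let $U\subset\GL_4(k)$ be the group of upper unitriangular
matrices, and denote its elementary matrices by $e_{ij}(x)$.

\begin{defi}
Set $Q:=U/e_{14}(k)$. Let $c_Q\in H^2(Q,\F_p)$ be the class of the central
extension
\[1\to\F_p\to U/e_{14}(\Ker\,\ell)\to Q\to1.\]
Let $u,w\in Q$ be the images of $e_{13}(1)$ and $e_{34}(1)$. Define a
homomorphism $\chi:Q\to\F_p$ by $\chi(g):=\ell(g_{34})$.
\end{defi}

Commutators in $Q$ are given by
\[[g,h]=e_{13}(g_{12}h_{23}-h_{12}g_{23})\;e_{24}(g_{23}h_{34}-h_{23}g_{34}).\]
The elements $u$ and $w$ have order $p$, the element $u$ is central, and
$\chi(u)=0$, $\chi(w)=1$. Since $[e_{13}(1),e_{34}(1)]=e_{14}(1)$ in $U$,
\begin{equation}\label{noncomm}
\text{the lifts of $u$ and $w$ to the extension $c_Q$ do not commute.}
\end{equation}

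\begin{lem}\label{lemQ}
If $K\subset Q$ has index at most $p$, then
$[K,K]=[Q,Q]=e_{13}(k)e_{24}(k)$.
\end{lem}

\begin{dem}
The pairs $(g_{12},g_{23})$, for $g\in K$ with $g_{34}=0$, form an
$\F_p$-subspace $V\subset k^2$ of dimension at least $3$. For each non-zero
$\F_p$-linear form $f$ on $k$, the alternating form $f\circ\det$ is
non-degenerate on the $4$-dimensional space $k^2$. It therefore does not vanish
on $V\times V$. So the values of $\det$ on $V\times V$ span $k$, and the
commutator formula gives $e_{13}(k)\subset[K,K]$. Using the elements with
$g_{12}=0$, one gets $e_{24}(k)\subset[K,K]$ in the same way.
\end{dem}

\begin{defi}
Set
\[P:=\{(g,t)\in Q\times\Z/p^2,\ \ t\equiv\chi(g)\bmod p\}.\]
The element $m_0:=(u,p)\in P$ is central, of order $p$. Set
$H_0:=P/\langle m_0\rangle$, and let $z_0\in H_0$ be the image of $(w,1)$.
\end{defi}

Since $\chi(u)=0$, the homomorphism $(g,t)\mapsto\chi(g)$ factors through $H_0$.
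We still denote it by $\chi$. The coordinate $t$ is injective on
$\langle m_0\rangle$. Comparing orders, we get an isomorphism
\begin{equation}\label{fibre}
P\stackrel\sim\longrightarrow
\{(h,t)\in H_0\times\Z/p^2,\ \ t\equiv\chi(h)\bmod p\},
\end{equation}
which sends $m_0$ to $(1,p)$.

\begin{lem}\label{lemstart}
The element $z_0\in H_0$ is transfer-trivial.
\end{lem}

\begin{dem}
By Lemmas \ref{lemcomm} and \ref{lemQ}, every subgroup of index at most $p$ in
$P$ has commutator subgroup $[Q,Q]\times\{0\}$. Since
$(w,1)^p=m_0\cdot(u^{-1},0)$ and $u\in[Q,Q]$, condition (T1) holds. If
$K\subset H_0$ has index $p$, then $[K,K]=[H_0,H_0]$. So every character of $K$
extends to $H_0$, and (T2) follows.
\end{dem}

\subsection{Extracting the $p$-th root of a character.}

\begin{prop}\label{propstep}
Let $z$ be a transfer-trivial element of a finite $p$-group $H$. Let
$K\subset H$ be a proper subgroup, and let $\lambda\in\widehat K$. There exist a
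surjection of finite $p$-groups $\pi:H'\to H$ and a transfer-trivial element
$z'\in H'$, such that $\pi(z')=z$ and $\lambda\circ\pi$ is the $p$-th power of a
character of $\pi^{-1}(K)$.
\end{prop}

\begin{dem}
Set $X:=H/K$, with base point $x_0$. Let $N$ be the group of complex monomial
matrices indexed by $X$, and view $\rho:=\Ind_K^H(\lambda)$ as a homomorphism
$H\to N$. Raising every entry to the $p$-th power is a surjective endomorphism
$\varphi$ of $N$. Its kernel is the diagonal group $M:=\mu_p^X$. Define
\[H':=\{(h,a)\in H\times N,\ \ \rho(h)=\varphi(a)\}.\]
The first projection $\pi$ makes $H'$ an extension of $H$ by $M$.

Let $\delta\in\widehat{H'}$ be given by $\delta(h,a):=\det(a)$. For $x\in X$, the
entry $a_{xx}$ defines a character $\epsilon_x$ of the stabilizer $H'_x$. On
$H'_{x_0}=\pi^{-1}(K)$ we have $\epsilon_{x_0}^p=\lambda\circ\pi$, which is the
required $p$-th root. For every $x$, the representation $(h,a)\mapsto a$ is
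induced from $\epsilon_x$. By (C3) and (C1),
\[\Cor_{H'_x}^{H'}(\epsilon_x)=\delta,\qquad
\delta^p=\Cor_K^H(\lambda)\circ\pi.\]
By (T2), $\delta$ maps the lifts of $z$ into $\mu_p$. Since $\delta(M)=\mu_p$, we
can choose a lift $z'$ with
\[\delta(z')=1.\]

We show that $z'$ is transfer-trivial. Let $L$ be a subgroup with
$M\subset L\subset H'$. For $x\in X$, set
\[\delta_{L,x}:=\Cor_{L_x}^L(\epsilon_x|_{L_x})\in\widehat L.\]
This is the determinant of the block of $a$ indexed by the orbit $Lx$. A
character of $L$ restricts to an $L$-invariant character of $M$. The latter has
the form $a\mapsto\prod_x a_{xx}^{n_x}$, with $n_x\in\Z/p$ constant on
$L$-orbits. Therefore $\widehat L$ is generated by the $\delta_{L,x}$, together
with the characters pulled back from $\pi(L)$.

For $L=H'$, this says that $\widehat{H'}$ is generated by $\delta$ and
$\widehat H$. So $z'$ satisfies (T1).

Now let $L\neq H'$, so that $\pi(L)\neq H$. The corestriction of a character
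pulled back from $\pi(L)$ is trivial on $z'$, by (C1) and by (T2) for $z$. By
(C1) and (C2),
\[\Cor_L^{H'}(\delta_{L,x})=\Cor_{L_x}^{H'}(\epsilon_x|_{L_x})
=\delta^{[H'_x:L_x]},\]
which is trivial on $z'$ too. Thus $z'$ satisfies (T2) for all proper subgroups
that contain $M$. The next Lemma shows that this is enough.
\end{dem}

\begin{lem}\label{lemclifford}
Let $M$ be an abelian normal subgroup of a finite $p$-group $H$. Assume that
$z\in H$ satisfies {\rm(T1)}, and satisfies {\rm(T2)} for the proper subgroups
that contain $M$. Then $z$ is transfer-trivial.
\end{lem}

\begin{dem}
Let $K\subset H$ be a subgroup of index $p$ that does not contain $M$, and let
$\lambda\in\widehat K$. The subgroup $K$ is normal. If $\lambda$ is
$H$-invariant, then it extends to $H$ because $H/K$ is cyclic, and
$\Cor_K^H(\lambda)(z)=1$ by (T1).

Otherwise $\rho:=\Ind_K^H(\lambda)$ is irreducible, of dimension $p$. An element
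of $M\setminus K$ acts by a monomial matrix with zero diagonal, so $M$ does not
act by scalars. The eigenspaces of $M$ are permuted transitively by $H$. Their
number is a power of $p$, larger than $1$ and at most $p$, so they are $p$ lines.
The stabilizer $L$ of one of these lines has index $p$ and contains $M$. It acts
on that line by a character $\nu$, and $\rho\simeq\Ind_L^H(\nu)$. Applying (C3)
twice gives
\[\Cor_K^H(\lambda)(z)=\det\rho(z)=\Cor_L^H(\nu)(z)=1.\]
\end{dem}

\begin{rem}\label{remtwo}
The Lemma is false for $p=2$. Take for $H$ the dihedral group of order $8$, and
for $M=\langle z\rangle$ its cyclic subgroup of order $4$. The transfer of $z$ to
$M$ is trivial, but its transfer to a Klein four-subgroup is $z^2\neq1$.
\end{rem}

\subsection{The limit, and the group $\Gamma$.}

\begin{prop}\label{propH}
There exist a pro-$p$-group $H$, a surjection $H\to H_0$, and a lift
$z_\infty\in H$ of $z_0$, such that $z_\infty^p\in[H,H]$, and such that $K^\ab$
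is torsion-free for every proper open subgroup $K\subset H$.
\end{prop}

\begin{dem}
Start with $(H_0,z_0)$, using Lemma \ref{lemstart}. Suppose that $z_i\in H_i$ is
transfer-trivial. There are finitely many pairs $(K,\lambda)$, with
$K\subset H_i$ a proper subgroup and $\lambda\in\widehat K$. Apply Proposition
\ref{propstep} to their pull-backs, one after the other. This gives a surjection
$H_{i+1}\to H_i$ along which all these characters become $p$-th powers, and a
transfer-trivial lift $z_{i+1}$ of $z_i$.

Set $H:=\varprojlim H_i$ and $z_\infty:=(z_i)_i$. Every character of $H$ comes
from some $H_i$, so it kills $z_\infty^p$. Every pair $(K,\lambda)$, with
$K\subset H$ proper and open, also comes from some $H_i$. So $\lambda$ is a
$p$-th power in $\widehat K$.
\end{dem}

The group $H^\ab$ itself has torsion, since $\chi(z_\infty)=1$. A central
extension removes it.

\begin{defi}
Choose a surjection $A\to H^\ab$, where $A$ is a product of copies of $\Z_p$,
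written multiplicatively. Choose $\alpha\in A$ with the same image as $z_\infty$
in $H^\ab$. Define
\[\Gamma:=H\times_{H^\ab}A,\qquad z:=(z_\infty,\alpha),\qquad m:=(1,\alpha^p).\]
\end{defi}

Since $z_\infty^p\in[H,H]$, the element $m$ belongs to $\Gamma$. By Lemma
\ref{lemcomm},
\begin{equation}\label{config}
m\text{ is central in }\Gamma,\qquad
z^pm^{-1}=(z_\infty^p,1)\in[\Gamma,\Gamma].
\end{equation}

\begin{lem}\label{lematf}
The group $\Gamma$ is absolutely torsion-free.
\end{lem}

\begin{dem}
Let $K\subset\Gamma$ be open. Its image $\overline K\subset H$ is open, and
$K^\ab$ embeds in $\overline K^\ab\times A$ by Lemma \ref{lemcomm}. If
$\overline K\neq H$, this product is torsion-free by Proposition \ref{propH}. If
$\overline K=H$, the image of $K^\ab$ lies in $H^\ab\times_{H^\ab}A=A$, which is
torsion-free as well.
\end{dem}

\subsection{A class that does not lift.}

Since $A$ is torsion-free, the composite $A\to H^\ab\xrightarrow{\chi}\F_p$ lifts
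to a homomorphism $\tilde\chi:A\to\Z/p^2$. Write $h_0$ for the image of $h\in H$
in $H_0$. Through \eqref{fibre}, the formula $(h,a)\mapsto(h_0,\tilde\chi(a))$
defines a homomorphism $\Gamma\to P$. It sends $m$ to $m_0$, because
$\tilde\chi(\alpha)\equiv1\bmod p$. It sends $z$ into the coset
$(w,1)\langle m_0\rangle$. Projecting to $Q$, we get a homomorphism
\begin{equation}\label{toQ}
f:\Gamma\to Q,\qquad f(m)=u,\qquad f(z)\in w\langle u\rangle.
\end{equation}

\begin{prop}\label{propobs}
The class $c:=f^*(c_Q)\in H^2(\Gamma,\F_p)$ does not lift to
$H^2(\Gamma,\Z/p^2)$.
\end{prop}

\begin{dem}
Suppose that it does. There is then a central extension
\[1\to\Z/p^2\to E\to\Gamma\to1,\]
whose quotient by $p\Z/p^2$ has class $c$. For $g\in\Gamma$, let $\tilde g\in E$
be any lift. Since $m$ is central, the formula
\[\phi(g):=[\tilde m,\tilde g]\]
defines a homomorphism $\phi:\Gamma\to\Z/p^2$. Clearly $\phi(m)=0$. By
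\eqref{config} we get $p\,\phi(z)=0$, so $\phi(z)\in p\Z/p^2$. Hence the lifts of
$m$ and $z$ to the extension $c$ commute. By \eqref{toQ}, so do the lifts of $u$
and $w$ to the extension $c_Q$. This contradicts \eqref{noncomm}.
\end{dem}

Lemma \ref{lematf} and Proposition \ref{propobs} already disprove (S).

\begin{rem}\label{remcentre}
The centre of $\Gamma$ is not a direct factor. Otherwise, projecting
\eqref{config} onto the centre would give $m=y^p$, with $y$ central. The lifts of
$m$ would then be central in every central extension of $\Gamma$ by $\F_p$. This
fails for $c$.
\end{rem}

\begin{rem}
In \cite[\S3]{DCF3}, a lift of $c$ is produced from two statements. Lemma 3.17
specialises a versal class to $c$, and Proposition 3.23 lifts the versal class by
descent. Both rely on \cite{F2}. Our example shows that they are not both true.
We have not traced the error further.
\end{rem}

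\section{Proof of Theorem \ref{main}, general case.}\label{secgen}

Set $G:=\Gamma\times\Z_p^{\N}$. By Lemmas \ref{lemcomm} and \ref{lematf}, it is
absolutely torsion-free. Let $t_1,t_2,\ldots\in H^1(G,\F_p)$ be the reductions of
the coordinates of $\Z_p^\N$. For $n\geq2$, define
\[c_n:=(c+t_1t_2)\,t_3\cdots t_n\in H^n(G,\F_p),\]
where products are cup-products.

Let $T$ be as in the Theorem. Then $g\in G$ acts on $T$ by $1+p\psi(g)$, for some
$\psi\in H^1(G,\F_p)$. The connecting homomorphism of
$0\to\F_p\to T\to\F_p\to0$ is
\[x\mapsto\beta(x)+\psi x,\]
where $\beta$ is the usual Bockstein. Suppose that $c_n$ lifts to $H^n(G,T)$.
Since $\beta$ is a derivation and $\beta(t_i)=0$, we get
\[\beta(c)\,t_3\cdots t_n+\psi\,(c+t_1t_2)\,t_3\cdots t_n=0.\]
Restrict this equation to $\Gamma\times\Z_p^n$, whose cohomology algebra is
\[H^*(\Gamma,\F_p)\otimes\Lambda(t_1,\ldots,t_n).\]
There, write $\psi=\psi_0+\sum a_it_i$, with $\psi_0\in H^1(\Gamma,\F_p)$ and
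$a_i\in\F_p$. The coefficient of $t_1t_2\cdots t_n$ gives $\psi_0=0$. The
coefficient of $t_3\cdots t_n$ gives $\beta(c)+\psi_0c=0$. Hence $\beta(c)=0$,
which contradicts Proposition \ref{propobs}. Theorem \ref{main} is proved.
\hfill$\square$

\section{What remains?}

The argument of \cite{DCF3} treats all primes alike, so it cannot be relied on
for $p=2$ either. By Remark \ref{remtwo}, our construction does not apply there.

\begin{qu}
Does (S) hold for $p=2$?
\end{qu}

Proposition \ref{propstep} may increase the number of generators, and it is
applied infinitely often.

\begin{qu}
Does (S) hold for finitely generated pro-$p$-groups?
\end{qu}

\section*{Appendix: smoothness in degree one.}

Corollary \ref{coro}(2) uses the following special case of
\cite[Theorem A]{DCF1}. We include a proof, so that nothing above depends on that
series of papers. The method, which factors a power of Frobenius through a
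permutation module, is due to De Clercq and Florence.

\begin{prop*}
If $(G,\Z/p^2)$ is $(1,1)$-cyclotomic, then $G$ is $(1,1)$-smooth.
\end{prop*}

\begin{dem}
Let $R$, $L$ and $c\in H^1(G,L)$ be as in the definition of smoothness. We may
assume $c\neq0$. Then $c$ comes from a finite $G$-submodule $V\subset L$, of
dimension $d\geq1$ over $\F_p$. Set $q:=p^{d-1}$ and
$X:=\Hom(V,\F_p)\setminus\{0\}$. For $\xi\in X$, define
\[N_\xi:=\prod_{\xi(y)=1}y\in\Sym^q(V),\qquad
F_\xi(Y):=\prod_{\xi(y)=0}(Y+y)\in\Sym(V)[Y],\]
where $y$ runs through $V$. The polynomial $F_\xi$ is monic of degree $q$, and it
is $\F_p$-linear in $Y$. Hence $F_\xi(v)=\xi(v)N_\xi$ for all $v\in V$.

In $\sum_\xi F_\xi$, the coefficient of $Y^{p^i}$, for $i<d-1$, is a
$\GL(V)$-invariant of degree $q-p^i$. By Dickson's theorem \cite{D}, the algebra
$\Sym(V)^{\GL(V)}$ is generated in degrees $p^d-p^j$, for $0\leq j<d$. These
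degrees are all at least $q$, so the coefficient vanishes. Since
$|X|\equiv-1\bmod p$, we obtain
\[\sum_{\xi\in X}\xi(v)N_\xi=-v^q\qquad(v\in V).\]

Because $R$ is perfect, the $q$-th power map $L\to L^{\otimes q}$ is an additive
bijection. Let $n_\xi\in L$ be the $q$-th root of the image of $N_\xi$. Then
$v=-\sum_\xi\xi(v)n_\xi$. So the inclusion $V\subset L$ is the composite of the
$G$-maps
\[V\to\F_p[X],\quad v\mapsto-\sum_\xi\xi(v)[\xi],\qquad\qquad
\F_p[X]\to L,\quad[\xi]\mapsto n_\xi.\]
Thus $c$ comes from $H^1(G,\F_p[X])$. By Shapiro's Lemma and the hypothesis, it
comes from $H^1(G,(\Z/p^2)[X])$.

Let $\W_2(L)$ be the Teichm\"uller lift of $L$. This is the invertible
$\W_2(R)$-module whose transition functions are the Teichm\"uller lifts of those
of $L$. It is $G$-linearized, and its reduction map has a $G$-equivariant
set-theoretic section $\tau:L\to\W_2(L)$. The $G$-map
\[(\Z/p^2)[X]\to\W_2(L),\qquad[\xi]\mapsto\tau(n_\xi),\]
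lifts $\F_p[X]\to L$. Therefore $c$ lifts to $H^1(G,\W_2(L))$.
\end{dem}

\end{document}
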